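\documentclass{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\hF}{\widehat{F}}
\newcommand{\hB}{\widehat{B}}
\newcommand{\oK}{\overline{K}}
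\newcommand{\oL}{\overline{\Lambda}}
\newcommand{\oO}{\overline{\mathcal{O}}}
\newcommand{\ep}{\epsilon}
\newcommand{\mun}{\mathbf{e}}
\newcommand{\ser}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{The Kurosh problem for division algebras over the rationals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a division ring that is generated by two elements as a $\mb{Q}$-algebra, is algebraic over $\mb{Q}$, and is infinite dimensional over its center. The field $\mb{Q}$ may be replaced by any finitely generated field of characteristic zero. This goes beyond the recent counterexample to Kurosh's division ring problem, in which the ground field is not prescribed. To a representation of a finitely presented algebra we attach a subproduct system, and we make the elements of a free algebra algebraic, one at a time, while keeping this system maximal among those with its first two fibers. Maximality survives specialization of the coefficients, and this is what keeps transcendental scalars out of the construction.
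\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection{Motivation: the Kurosh problem over a given field}

An algebra over a field $k_0$ is \emph{algebraic} if each of its elements is a root of a nonzero polynomial over $k_0$. In 1941 Kurosh \cite{Kurosh} asked whether a finitely generated algebraic algebra must be finite dimensional. Golod's nil algebras \cite{Golod} show that it need not be. For division algebras the question reads as follows (see \cite{BR,GL}).

\medskip
\emph{Let $k_0$ be a field. Is every division algebra that is algebraic over $k_0$, and finitely generated as a $k_0$-algebra, finite dimensional over $k_0$?}
\medskip

Here the ground field matters. The answer is yes for algebraically closed fields, for real closed fields by the theorem of Frobenius, and for finite fields by a theorem of Jacobson \cite{Jacobson}. A negative answer for \emph{some} field was obtained only recently.

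\begin{theorem}[\cite{OpenAI}]\label{thm:known}
There is a countable division ring of characteristic zero which, as an algebra over its center, is algebraic, two-generated and infinite dimensional.
\end{theorem}

This statement gives no control over the center. In particular it leaves the problem open over $\mb{Q}$, where it asks for a finitely generated division algebra of infinite dimension in which every element generates a number field. We settle that case.

\begin{theorem}\label{thm:main}
Let $k_0$ be a countable field of characteristic zero with a discrete valuation whose residue field has cyclic extensions of infinitely many prime degrees. Then there is a division algebra which is generated by two elements as a $k_0$-algebra, is algebraic over $k_0$, and is infinite dimensional over its center.
\end{theorem}

\begin{corollary}\label{cor:main}
The Kurosh problem for division algebras has a negative answer over $\mb{Q}$, and over every finitely generated field of characteristic zero.
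\end{corollary}

Theorem \ref{thm:main} implies Theorem \ref{thm:known}, and the proof does not use \cite{OpenAI}. Our comparison is with the result stated there, and we claim no priority for any technique that the two constructions may share.

\subsection{Background: from counting relations to maximal subproduct systems}

As in Golod's construction, we list the elements $f_1,f_2,\ldots$ of a free algebra and impose relations $P_j(f_j)=0$ one by one. If every $P_j$ is irreducible, then the quotient is either zero or a division algebra. What is needed is a property of finite sets of relations that forces infinite dimension and can be kept at each step. For periodic groups, Olshanskii and Osin \cite{OO} use largeness in this way. We use the existence of a representation in a finite dimensional division algebra with a sufficiently rich space of noncommutative deformations.

A deformation argument naturally produces a polynomial $P_j$ over a field of Laurent series. To obtain algebraic coefficients we have to specialize. But the property to be kept consists of infinitely many conditions, and infinitely many nonempty Zariski open sets may have no algebraic point in common.

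We get around this with the subproduct systems of Shalit and Solel \cite{SS}. They replace a homogeneous ideal by a sequence of spaces satisfying
\[
X(m+n)\subseteq X(m)\otimes X(n),
\]
and they single out the \emph{maximal} system with prescribed initial fibers \cite[Sections 6 and 7]{SS}. The algebra of deformations of a representation has such a system. Under specialization its fibers can only grow. If the system is maximal and its first two fibers are held fixed, then they cannot grow. \textbf{Thus finitely many conditions control the deformations to all orders.} The same applies to the traces on the algebra. Most of the paper is spent in showing that an arbitrary element can be made algebraic without losing maximality.

Several other ingredients have a history. Infinite tensor products of division algebras of coprime degrees go back to K\"othe \cite{Koethe}. Our model relations are preprojective relations, and for one such relation Lemma \ref{lem:irreducible}(1) is a case of the results of Crawley-Boevey \cite{CB}. Traces on representation varieties of this kind were studied by Etingof and Ginzburg \cite{EG}. The cycles of Section \ref{sec:null} correspond to periodic point modules in the sense of \cite{ATV}, and the universal algebra of Section \ref{sec:charts} is a variant of a construction of Bergman \cite{Bergman}.

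\subsection{Some preliminaries}

Algebras are associative and unital. Fields, apart from residue fields, have characteristic zero, and $\oK$ is an algebraic closure of $K$.

For a finite dimensional $K$-space $E$, let $F=F_E=\bigoplus_n F_n$ be the tensor algebra of $E^*$. An element of $F_n$ is an $n$-linear form on $E$. It is also a homogeneous noncommutative polynomial, which can be evaluated at $A\in E\otimes R$ for any algebra $R$. We write $\hF=K\ser{E^*}=\prod_n F_n$, and $\fn$ for its maximal ideal. The \emph{initial term} of a series is its nonzero component of least degree, and that degree is its \emph{order}. To \emph{restrict} a series to a subspace of $E$ is to restrict each of its components.

In a complete algebra, ideals and the span $[\,\cdot\,,\cdot\,]$ of the commutators are taken closed, and extensions of scalars are completed. Closed subspaces of $\hF$ are the annihilators of subspaces of $\bigoplus E^{\otimes n}$. Hence their finite sums are closed, and sums and intersections commute with extension of scalars.

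A \emph{local algebra} is a quotient $\Lambda=\hF/I$ by a proper ideal. Its maximal ideal is $\fm$, and its \emph{tangent space} is $(\fm/\fm^2)^*$. The presentation is \emph{minimal} if $I\subseteq\fn^2$. By the formal inverse function theorem, any lifts of a basis of $\fm/\fm^2$ give a minimal presentation, and two minimal presentations differ by an automorphism of $\hF$.

We shall use the following form of elementary perturbation theory.

\begin{lemma}\label{lem:blocks}
Let $R$ be a ring that is complete with respect to an ideal $\fa$. Let $M=M_0+M_1$ be a matrix over $R$, where $M_1$ has entries in $\fa$, and $M_0$ is block diagonal with blocks $\gamma_\alpha 1$. Assume that the $\gamma_\alpha$ are central and that their differences are invertible. Then $M$ is conjugate, by a matrix $U\equiv 1 \bmod \fa$, to a block diagonal matrix $M'$. For any such $U$,
\[
M'_{\alpha\alpha}\equiv\gamma_\alpha+(M_1)_{\alpha\alpha} \mod \fa^2 .
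\]
If the diagonal blocks of $M_1$ vanish, then
\begin{equation}\label{eq:second}
M'_{\alpha\alpha}\equiv\gamma_\alpha+\sum_{\beta\neq\alpha}\frac{(M_1)_{\alpha\beta}(M_1)_{\beta\alpha}}{\gamma_\alpha-\gamma_\beta}\mod\fa^3 .
\end{equation}
\end{lemma}
\begin{proof}
If $W$ has entries in $\fa^n$, conjugation by $1+W$ adds $[W,M_0]$ modulo $\fa^{n+1}$. So the off-diagonal blocks can be removed order by order. The formulas follow by comparing blocks in $MU=UM'$.
\end{proof}

An \emph{iterated Laurent field} over $k$ is a field $k((\ep_1))\cdots((\ep_l))$ with $l\geq0$. A finite dimensional central division $k$-algebra remains a division algebra over such a field. The tensor product of two central division algebras of coprime degrees is a division algebra \cite{Pierce}.

Henselian discretely valued fields are large, and a large field $k$ is existentially closed in $k((\ep))$ \cite[Proposition 1.1]{Pop96}, \cite{Pop10}. Applied to one variable at a time, this gives the following statement.

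\begin{theorem}[Pop]\label{thm:Pop}
Let $k$ be a Henselian discretely valued field, and let $K$ be an iterated Laurent field over $k$. Every finitely generated $k$-subalgebra of $K$ admits a $k$-homomorphism to $k$.
\end{theorem}

\subsection{Detailed overview of the paper}

Part 1 concerns local algebras. Section \ref{sec:local} defines their subproduct systems. Section \ref{sec:null} introduces a family of maximal systems $X_s$ and proves a Nullstellensatz for them. In Section \ref{sec:standard} we show that the \emph{standard} local algebras are recognized by their fibers (Theorem \ref{thm:maximal}), and so are stable under specialization (Corollary \ref{cor:special}).

Part 2 contains the construction. Section \ref{sec:charts} defines \emph{charts}, which are families of representations parameterized by a local algebra, and shows how to move a chart to a bigger division algebra. In Section \ref{sec:normal} a given element is brought to diagonal form. In Section \ref{sec:freeze} its eigenvalues are made constant. These conditions need not be independent: the eigenvalues of a commutator add up to zero, for instance. Each such dependence leaves behind a quadratic relation, which is why we need the whole family $X_s$ and not only free algebras. Section \ref{sec:proof} completes the proof.

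\part{Subproduct systems and local algebras}

\section{The subproduct system of a local algebra}\label{sec:local}

We use the algebraic version of the standard subproduct systems of \cite{SS}. A \emph{subproduct system} on $E$ is a sequence of subspaces $X(n)\subseteq E^{\otimes n}$ with $X(0)=K$ and $X(m+n)\subseteq X(m)\otimes X(n)$. Annihilators give a bijection between subproduct systems and proper homogeneous ideals of $F_E$. The maximal system with $X(1)=E$ and a given $X(2)$ corresponds to the ideal generated by $X(2)^\perp$.

\begin{definition}
Let $\Lambda=\hF/I$. The \emph{fiber} $X_\Lambda(n)\subseteq E^{\otimes n}$ is the annihilator of the initial terms of degree $n$ of elements of $I$. The \emph{cyclic fiber} $X^\circ_\Lambda(n)$ is defined in the same way from $I+[\hF,\hF]$.
\end{definition}

Then $X_\Lambda$ is a subproduct system, and
\begin{equation}\label{eq:dims}
\dim\frac{\Lambda}{\fm^j}=\sum_{n<j}\dim X_\Lambda(n),\qquad
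\dim\frac{\Lambda}{\fm^j+[\Lambda,\Lambda]}=\sum_{n<j}\dim X^\circ_\Lambda(n).
\end{equation}

An element of $[\hF,\hF]$ has no constant or linear term, and its quadratic part is an alternating form.

\begin{definition}
A local algebra is \emph{$s$-traceless} if it has a presentation $\hF_E/(r_1,\ldots,r_s)$ in which the $r_p$ lie in $[\hF,\hF]$ and have linearly independent quadratic parts. Its \emph{rank} is the least rank of a nontrivial $\oK$-linear combination of these quadratic parts. If $s=0$, the rank is $\dim E$.
\end{definition}

Automorphisms of $\hF$ preserve $[\hF,\hF]$, so these notions can be tested in any minimal presentation.

\begin{lemma}\label{lem:descent}
A local algebra that becomes $s$-traceless over an extension field is $s$-traceless, with the same rank.
\end{lemma}
\begin{proof}
Let $\hF/I$ be a minimal presentation. The quadratic parts of the elements of $I\cap[\hF,\hF]$ form a space of dimension $s$, since this is so over the extension. Choose $r_1,\ldots,r_s\in I\cap[\hF,\hF]$ whose quadratic parts are a basis. Over the extension, and modulo $\fn I+I\fn$, they are obtained from the given generators by an invertible scalar matrix. Hence they generate $I$.
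\end{proof}

\section{The systems $X_s$ and their Nullstellensatz}\label{sec:null}

\subsection{The model relations}

Fix $s\geq0$ and put $a=2s+2$. Let $E_s$ be the space with coordinates
\[
z_1,\ z_2,\qquad y_i,\qquad v_{pi}\qquad(1\leq i\leq a,\ 1\leq p\leq s).
\]
Let $J\subseteq F=F_{E_s}$ be the ideal generated by
\[
\omega_p=\sum_{i=1}^a(y_iv_{pi}-v_{pi}y_i),\qquad 1\leq p\leq s .
\]
The corresponding system $X_s$ is the maximal one with $X_s(1)=E_s$ and $X_s(2)=\bigcap_p\ker\omega_p$. We write $X_s^\circ(n)$ for the annihilator of the degree $n$ part of $J+[F,F]$.

The variables $z_1,z_2$ do not occur in the relations. We call $Z=\{y=v=0\}\subseteq E_s$ the \emph{free plane}.

In the rest of this section $K$ is algebraically closed. For $m\geq2$ put
\[
V_m=\{A\in E_s\otimes M_m(K):\ \omega_p(A)=0\text{ for all }p\}.
\]
This variety is invariant under scaling, under conjugation, and under translation by $Z\otimes M_m(K)$. It contains every tuple of diagonal matrices.

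A \emph{cycle} of length $n$ is a sequence $(\xi_i)_{i\in\mb{Z}/n}$ in $E_s$ with $\omega_p(\xi_i,\xi_{i+1})=0$ for all $p$ and $i$. Let $\mun_{ij}$ be the matrix units. A cycle gives a point $A=\sum_i\xi_i\otimes\mun_{i,i+1}$ of $V_m$ for every $m\geq n$, after padding with zeros. If $w\in F_n$ and $w^\circ$ is the sum of its $n$ cyclic rotations, then
\begin{equation}\label{eq:cycle}
\tr w(A)=w^\circ(\xi_1,\ldots,\xi_n).
\end{equation}

\begin{lemma}\label{lem:irreducible}
\begin{enumerate}
\item $V_m$ is irreducible.
\item For $n\geq3$, the equations of cycles generate a prime ideal in the coordinate ring of $E_s^n$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may ignore the variables $z_1,z_2$. In both cases the equations have the form $L_y(v)=0$, where $y$ ranges over a space $U_1$, and $L_y:U_2\to U_3$ is a linear map depending linearly on $y$. We claim that it suffices to prove
\begin{equation}\label{eq:incidence}
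\dim\{(y,h)\in U_1\times U_3^*:\ h\neq0,\ h\circ L_y=0\}<\dim U_1 .
\end{equation}
Indeed, (\ref{eq:incidence}) says that the set of $y$ for which $L_y$ has corank $c\geq1$ has codimension greater than $c$. The solutions lying over these sets then have dimension less than $\dim U_1+\dim U_2-\dim U_3$, so they contain no component. The other solutions form a vector bundle over an open subset of $U_1$, and there the equations have independent differentials. Thus the scheme is an irreducible, generically reduced complete intersection, and so it is integral.

(1) Here $U_1=M_m^a$ and $U_3=U_3^*=\mathfrak{sl}_m^s$, and $h\circ L_y=0$ means that every $h_p$ commutes with every $y_i$. Let $c$ be the largest codimension of the centralizer of an $h_p$. Then $c\geq 2m-2\geq m$. The matrices whose conjugacy class has dimension at most $c$ form a set of dimension at most $c+m\leq2c$, because finitely many classes share a characteristic polynomial. So the pairs with a given $c$ have dimension at most $2sc+a(m^2-c)<am^2$.

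(2) Here $y=(y^{(i)})\in(K^a)^n$ and $h=(h_{p,i})\in K^{sn}$, and $h\circ L_y=0$ reads
\[
h_{p,i-1}\,y^{(i-1)}=h_{p,i}\,y^{(i+1)}\qquad\text{for all }p,i .
\]
Note that $i-1\neq i+1$. Let $q\geq1$ be the number of $i$ for which some $h_{p,i}$ is nonzero. At least $q$ of the unknowns $y^{(i)}$ occur in this system, and each equation involves at most two of them. So it has rank at least $q/2$. The pairs with a given $q$ have dimension at most $sq+an-aq/2<an$.
\end{proof}

\subsection{Polynomials and traces are detected by matrices}

The Nullstellensatz of \cite{SS} tests polynomials on Hilbert space operators. We need a version for matrices that also sees traces.

\begin{theorem}\label{thm:null}
Let $w\in F_n$ with $n\geq1$, and let $m\geq2n+5$.
\begin{enumerate}
\item If $w^\circ$ vanishes on all cycles, in particular if $\tr w=0$ on $V_m$, then $w\in J+[F,F]$.
\item If $\tr(z_1^{n+1}w)=0$ on $V_m$, then $w\in J+[z_1,F]$.
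\item If $w=0$ on $V_m$, then $w\in J$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) For $n\leq2$ the form $w^\circ$ is symmetric and constant sequences are cycles, so $w^\circ=0$. For $n\geq3$, Lemma \ref{lem:irreducible} places $w^\circ$ in the ideal generated by the $\omega_p(\xi_i,\xi_{i+1})$. Taking multilinear components, we see that $w^\circ$ is a sum of rotations of elements of $J$. In both cases we conclude from $w^\circ\equiv nw \bmod[F,F]$. By (\ref{eq:cycle}), this part only requires $m\geq n$.

(2) Here we only use $m\geq 2n+1$. By (1), $z_1^{n+1}w\in J+[F,F]$. Define a linear map $\Psi:F_{2n+1}\to F_n/[z_1,F_{n-1}]$ by sending a word that is a rotation of $z_1^{n+1}u$ to $u$, and all other words to $0$. A cyclic word of length $2n+1$ has at most one run of $z_1$'s longer than $n$. So $u$ is determined up to moving $z_1$'s from one end to the other, and $\Psi$ is well defined. It kills commutators. It maps $J$ into the image of $J$, because $z_1$ does not occur in any $\omega_p$. Finally, $\Psi(z_1^{n+1}w)=w$.

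(3) By (2), $z_2wz_2\in J+[z_1,F]$. Apply the linear map that sends a word $z_2uz_2$ to $u$ and all other words to $0$. It kills $[z_1,F]$ and preserves $J$.
\end{proof}

\section{Local algebras with a maximal subproduct system}\label{sec:standard}

\begin{definition}
An ideal of $\hF_{E_s}$ is \emph{standard} if it is generated by elements $r_1,\ldots,r_s$ of $[\hF,\hF]$ with initial terms $\omega_1,\ldots,\omega_s$. A local algebra is \emph{standard} if it is isomorphic to the quotient by a standard ideal, for some $s$.
\end{definition}

\subsection{Points of $V_m$ lift to arcs}

Let $\Delta$ be a central simple $K$-algebra of degree $m\geq2$. Let $\tr$ be its reduced trace, and put $\Delta^0=\ker\tr$. A solution $A_0\in E_s\otimes\Delta$ of the equations $\omega_p=0$ is \emph{regular} if the elements $y_i(A_0)$ generate $\Delta$. In that case the derivative of $(\omega_1,\ldots,\omega_s)$ at $A_0$ maps the $v$-directions onto $(\Delta^0)^s$, because only scalars commute with all the $y_i(A_0)$.

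Regular points are therefore the $K$-points of a vector bundle over a nonempty open subset of $\Delta^a$. By Lemma \ref{lem:irreducible} they are Zariski dense in $V_m$, once $\Delta\otimes\oK$ is identified with $M_m(\oK)$. A statement holds for \emph{generic} $A_0$ if it holds for all regular points in a nonempty open subset of $V_m$.

\begin{lemma}\label{lem:arc}
Let $(r_1,\ldots,r_s)$ be a standard ideal and let $A_0$ be regular. There is $A\in E_s\otimes\Delta[[\ep]]$ with $A\equiv A_0\bmod\ep$ and $r_p(\ep A)=0$ for all $p$.
\end{lemma}
\begin{proof}
The map $A\mapsto(\ep^{-2}r_p(\ep A))_p$ reduces to $(\omega_p)_p$ modulo $\ep$. It takes values in $\Delta^0[[\ep]]^s$, since $r_p\in[\hF,\hF]$. If its value at a lift of $A_0$ is divisible by $\ep^n$, then adding $\ep^n$ times a suitable $v$-direction makes it divisible by $\ep^{n+1}$.
\end{proof}

\subsection{Standard algebras are recognized by their fibers}

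\begin{theorem}\label{thm:maximal}
Let $\Lambda=\hF_{E_s}/I$, where $I$ contains elements with initial terms $\omega_1,\ldots,\omega_s$. Then
\[
X_\Lambda(n)\subseteq X_s(n)\qquad\text{and}\qquad X^\circ_\Lambda(n)\subseteq X^\circ_s(n)
\]
for all $n$. All these inclusions are equalities if and only if $I$ is standard.
\end{theorem}
\begin{proof}
The inclusions are immediate. Let $I$ be standard, and let $w$ be the initial term of an element of $I$, or of $I+[\hF,\hF]$. Evaluate that element on the arcs of Lemma \ref{lem:arc}, with $\Delta=M_m(K)$ and $m$ large. We find that $w$, or respectively $\tr w$, vanishes at all regular points. By Theorem \ref{thm:null}, $w$ lies in $J$, or respectively in $J+[F,F]$. This gives the equalities.

Conversely, assume the equalities. Since the initial terms of $I$ lie in $J$, any elements $r_p\in I$ with initial terms $\omega_p$ generate $I$. Suppose that the components of $r_p$ of degree less than $n$ lie in $[F,F]$, where $n\geq3$. The component of degree $n$ is zero or an initial term of $I+[\hF,\hF]$, so it lies in $J+[F,F]$. By subtracting an element of $I\cap\fn^n$ we can move it into $[F,F]$. These corrections converge.
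\end{proof}

By a \emph{finitely presented augmented algebra} we mean $B=K\langle b_1,\ldots,b_N\rangle/(\cS)$, where $\cS$ is a finite set of polynomials without constant term. We write $\fb=(b_1,\ldots,b_N)$, and $\hB$ for the $\fb$-adic completion.

\begin{corollary}\label{cor:special}
Suppose that $\hB$ is standard. There is a finite set $\Sigma\subseteq K$, containing the coefficients of $\cS$, with the following property. If $C\subseteq K$ is a $\mb{Q}$-subalgebra containing $\Sigma$, and $B_0$ is obtained by applying to $\cS$ a homomorphism from $C$ to a field, then $\hB_0$ is standard.
\end{corollary}
\begin{proof}
Choose linear combinations $t$ of the $b_i$ that serve as the coordinates of a standard presentation. Modulo $(\cS)$, every $b_i$ lies in $\operatorname{span}(t)+\fb^2$, and every $\omega_p(t)$ lies in $\fb^3$. These facts are expressed by finitely many polynomial identities. Let $\Sigma$ contain the coefficients of $\cS$, of $t$ and of these identities. Then $\hB_0=\hF_{E_s}/I_0$, where $I_0$ contains elements with initial terms $\omega_p$.

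For each $j$, the spaces $B/\fb^j$ and $B/(\fb^j+[B,B])$ are cokernels of matrices over $C$, so their dimensions do not drop under specialization. By (\ref{eq:dims}) and Theorem \ref{thm:maximal}, all the fibers and cyclic fibers of $\hB_0$ must be the maximal ones. By the same theorem, $I_0$ is standard.
\end{proof}

\subsection{Algebras of large rank have standard quotients}

\begin{proposition}\label{prop:cut}
For each $s$ there is a number $R_s$ with the following property. Let $\Lambda$ be $s$-traceless of rank at least $R_s$, with tangent space $E$. Let $\cL$ be a finite set of subspaces of $E^*\otimes\oK$ of dimension one or two. Then there is a $K$-linear embedding $E_s\subseteq E$ such that
\begin{enumerate}
\item the quadratic parts of the relations restrict to $\omega_1,\ldots,\omega_s$;
\item restriction to the free plane $Z$ is injective on every member of $\cL$.
\end{enumerate}
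The quotient of $\Lambda$ by any lifts of a basis of $E_s^\perp\subseteq\fm/\fm^2$ is standard.
\end{proposition}
\begin{proof}
If $s=0$, take $R_0=4$ and a generic embedding. Let $s\geq1$, let $\omega'_p$ be the quadratic parts, and let $R$ be the rank. For a subspace $L$ of $E^*\otimes\oK$, let $N(L)$ be the closed set of vectors $\xi$ for which the forms $\omega'_p(\xi,\cdot)$ are linearly dependent modulo $L$. It is a union, parameterized by $\mb{P}^{s-1}$, of subspaces of codimension at least $R-\dim L$. So its codimension is greater than $R-\dim L-s$.

We choose the images $\xi_1,\ldots,\xi_g$ of the basis of $E_s$ successively, beginning with the basis of $Z$, so that all the forms $\omega'_p(\xi_i,\cdot)$ are linearly independent. Let $L_j$ be the span of those with $i<j$. Condition (1) prescribes the values $\omega'_p(\xi_i,\xi_j)$ for $i<j$, and so confines $\xi_j$ to a nonempty affine subspace of codimension $s(j-1)$. If $R\geq 2sg$, this subspace is not contained in $N(L_j)$, and a generic $K$-point of it will do.

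For (2), choose $\xi_1$ so that for each $L\in\cL$ it lies outside $N(L)$ and is not annihilated by $L$. A nonzero form in $L$ that vanishes at $\xi_1$ is unique up to a scalar, and does not lie in $L_2$. Since $\xi_2$ ranges over the annihilator of $L_2$, this form is nonzero at a generic $\xi_2$.

For the last assertion, take the lifts as part of a system of coordinates. The relations of the quotient are then the restrictions to $E_s$ of those of $\Lambda$.
\end{proof}

\part{Algebraic division algebras}

Throughout this part, $k$ is a countable Henselian discretely valued field of characteristic zero. We fix an infinite set $\Pi$ of primes, and assume that for each $m\in\Pi$ there is a central division $k$-algebra $\Delta_m$ of degree $m$. The letter $K$ denotes an iterated Laurent field over $k$, and $K\langle x\rangle=K\langle x_1,x_2\rangle$.

\section{Charts and their amplifications}\label{sec:charts}

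\subsection{Charts}

\begin{definition}
Let $\cR\subseteq K\langle x\rangle$ be a finite set. A \emph{chart for $\cR$ over $K$} is a triple $(D,B,\pi)$, where
\begin{enumerate}
\item $D$ is a tensor product of finitely many of the $\Delta_m$, with distinct $m$;
\item $B$ is a finitely presented augmented $K$-algebra;
\item $\pi:K\langle x\rangle\to D\otimes_kB$ is a $K$-homomorphism that kills $\cR$ and induces a surjection onto $D\otimes_kB/\fb^2$.
\end{enumerate}
The chart is \emph{standard} if $\Lambda=\hB$ is standard.
\end{definition}

The algebra $D_K=D\otimes_kK$ is a division algebra, and the image of $\pi$ is dense in $D\otimes_k\Lambda$. Dividing $B$ by finitely many elements of $\fb$ gives another chart for $\cR$. When these elements are chosen as in Proposition \ref{prop:cut}, we say that the chart has been \emph{cut down} to a standard one.

\begin{lemma}\label{lem:generate}
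Let $\Delta$ be a central simple $K$-algebra generated by a tuple $A\in\Delta^g$. Let $T\subseteq\Delta^g$ be a subspace that contains no nonzero tuple of the form $[c,A]$ with $c\in\Delta$. Let $Y\in\Delta^g\otimes T^*$ be the inclusion of $T$. Then $A+Y$ generates $\Delta\otimes(K\oplus T^*)$, where $T^*T^*=0$.
\end{lemma}
\begin{proof}
The subalgebra generated maps onto $\Delta$. So it meets $\Delta\otimes T^*$ in a sub-bimodule, which has the form $\Delta\otimes U$. If $\eta\in T$ is annihilated by $U$, then $A\mapsto\eta$ extends to a $K$-derivation of $\Delta$. Such a derivation is inner, so $\eta=0$.
\end{proof}

\begin{example}\label{ex:start}
Let $m\in\Pi$ and let $A\in\Delta_m^2$ generate $\Delta_m$. The tuples $[c,A]$ form a subspace of codimension $m^2+1$, so we can choose $T$ as in the lemma with $\dim T=4$. The substitution $x\mapsto A+Y$, with $B=F_T$, is a standard chart over $k$ for $\cR=\emptyset$. Here $s=0$.
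\end{example}

\subsection{Moving a chart to a bigger division algebra}

Let $(D,B,\pi)$ be a standard chart over $K$. Write $\Lambda=\hF_{E_s}/(r_1,\ldots,r_s)$, with a tuple of coordinates $t$ chosen in $B$. Let $m\in\Pi$ be prime to $\deg D$, and put
\[
\Delta=\Delta_m\otimes_kK,\qquad\cO=K[[\ep]],\qquad K'=K((\ep)).
\]
Choose a regular point $A_0\in E_s\otimes\Delta$ and an arc $A$ as in Lemma \ref{lem:arc}.

Let $S$ be a complement to $\{[c,A_0]:c\in\Delta\}$ in $E_s\otimes\Delta$ that contains all the $z$-directions and $v$-directions. It exists because $A_0$ is regular. Let $T\subseteq S$ be the kernel in $S$ of the derivative of $(\omega_p)_p$ at $A_0$. Then $T$ contains $Z\otimes\Delta$ and has codimension $(s+1)(m^2-1)$ in $E_s\otimes\Delta$. It is a complement to the directions of conjugation in the tangent space of $V_m$ at $A_0$.

Let $B'$ be the universal $K'$-algebra with a $K$-homomorphism $\varphi:B\to\Delta\otimes_KB'$ such that $\varphi(t)\in\ep A+S\otimes_KB'$. Its generators are the coefficients, in a basis of $\Delta$, of the images of the generators of $B$. The relations of $B$ and the condition on $\varphi(t)$ give finitely many relations among them. The homomorphism $B\to\Lambda\to\Delta[[\ep]]$, $t\mapsto\ep A$, gives an augmentation of $B'$. We call
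\[
(D',B',\pi')=(D\otimes_k\Delta_m,\ B',\ (1\otimes\varphi)\circ\pi)
\]
an \emph{amplification of degree $m$}. We write $\Lambda'=\widehat{B'}$, and $\fm'$ for its maximal ideal.

\begin{proposition}\label{prop:amplify}
There is $Y\in S\otimes\cO\ser{T^*}$, without constant term, with the following properties.
\begin{enumerate}
\item $\Lambda'=K'\ser{T^*}/(\tau_1,\ldots,\tau_s)$, where $\tau_p=\ep^{-2}\tr r_p(\ep(A+Y))$, and $\varphi$ is given by the substitution $t\mapsto\ep(A+Y)$.
\item Modulo $\ep$, the linear part of $Y$ is the inclusion of $T$, and the restriction of $Y$ to $Z\otimes\Delta$ is linear.
\item Modulo $\ep$, the quadratic parts of the $\tau_p$ vanish on $Z\otimes\Delta$, and every nontrivial combination of them has rank at least $2m^2$.
\item $\Lambda'$ is $s$-traceless of rank at least $2m^2$, and $(D',B',\pi')$ is a chart for $\cR$ over $K'$.
\end{enumerate}
\end{proposition}
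\begin{proof}
Let $R$ be a finite dimensional local $K'$-algebra with residue field $K'$. Consider a homomorphism $B\to\Delta\otimes R$ that lifts the point $\ep A$. It sends the generators of $\fb$ to elements of $\ep\Delta[[\ep]]$ plus elements of a nilpotent ideal. So the images of the $\fb^n$ tend to zero $\ep$-adically, and the homomorphism extends continuously to $\Lambda$. It follows that $\Lambda'$ is the quotient of $K'\ser{S^*}$ by the coefficients of the elements $\ep^{-2}r_p(\ep(A+Y))$, where $Y$ is the inclusion of $S$.

These series have coefficients in $\cO$. Split them according to $\Delta=\Delta^0\oplus K$, and choose a complement $T_1$ to $T$ in $S$. Modulo $\ep$, the linear part of the $\Delta^0$-components kills $T$ and maps $T_1$ isomorphically onto $(\Delta^0)^s$. By the formal implicit function theorem over $\cO$, we can solve these equations uniquely for the $T_1$-coordinates in terms of the $T$-coordinates. Denote the solution again by $Y$. The remaining equations are $\tau_p=0$, which proves (1). Modulo $\ep$ the equations do not involve the $z$-directions, so (2) follows from uniqueness.

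The trace of a commutator of matrices over a ring is a sum of commutators in that ring. Hence each $\tau_p$ lies in the commutator space. Modulo $\ep$ we have $\tau_p\equiv\tr\omega_p(A_0+Y)=\tr\omega_p(Y)$. Its quadratic part is the restriction to $T$ of the tensor product of $\omega_p$ with the trace form of $\Delta$. On $E_s\otimes\Delta$, a nontrivial combination of these forms has rank $2am^2$. Restriction to a subspace of codimension $c$ lowers a rank by at most $2c$. So the rank on $T$ is at least $2am^2-2(s+1)m^2\geq2m^2$, which proves (3).

Given a nontrivial combination with coefficients in $\overline{K'}$, scale it so that the least valuation of a coefficient is zero. Its rank is at least the rank of its reduction. Since also $\dim T\geq2m^2$, this gives the first half of (4).

It remains to prove surjectivity. The $K'$-span of the image of $K\langle x\rangle$ in $D'\otimes\Lambda'/\fm'^2$ is finite dimensional, so it is $\ep$-adically closed. By density it contains the image of $D\otimes\Lambda$, and in particular $D$ and the entries of the tuple $A+Y$. Reduction modulo $\ep$ shows that $A$ generates $\Delta\otimes K'$, and that $S\otimes K'$ contains no nonzero tuple $[c,A]$. Now apply Lemma \ref{lem:generate}.
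\end{proof}

In particular, every amplification of sufficiently large degree can be cut down to a standard chart.

\begin{corollary}\label{cor:infinite}
If $\cR\subseteq k\langle x\rangle$ has a standard chart, then $k\langle x\rangle/(\cR)$ is infinite dimensional.
\end{corollary}
\begin{proof}
After extension of scalars it maps onto $D'_{K'}$, and $m$ can be arbitrarily large.
\end{proof}

\section{A diagonal form for one element}\label{sec:normal}

In this section and the next we fix $f\in k\langle x\rangle$ and a finite set $\cR\subseteq k\langle x\rangle$ that has a standard chart. Charts are charts for $\cR$, over arbitrary iterated Laurent fields. A \emph{generic amplification} is one with $m$ sufficiently large and $A_0$ generic.

\subsection{The eigenvalues to first order}

Given a chart with tangent space $E$, let $f_0\in D_K$ be the constant term of $\pi(f)$, and let $P$ be its minimal polynomial over $K$. It is irreducible. Identify $D\otimes\oK$ with a matrix algebra, and let $\oL$ be the extension of $\Lambda$ to $\oK$. Every root $\lambda$ of $P$ is an eigenvalue of $f_0$ of the same multiplicity $\mu=\deg D/\deg P$, which we call the \emph{multiplicity} of the chart. By Lemma \ref{lem:blocks}, $\pi(f)$ is conjugate over $\oL$ to
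\[
\bigoplus_\lambda(\lambda+f_\lambda),\qquad f_\lambda\in M_\mu(\fm\oL).
\]

Let $L_\lambda$ be the linear part of $f_\lambda$. The $L_\lambda$ are the blocks of a $K$-linear map $L$ from $E$ to the centralizer of $f_0$ in $D_K$, namely the linear part of $P'(f_0)^{-1}P(\pi(f))$. The chart is \emph{active} if $L\neq0$. A nonzero value of $L$ lies in a division algebra, so all its blocks are invertible and diagonalizable.

\begin{lemma}\label{lem:active}
Suppose that $P(\pi(f))\neq0$ in $D\otimes\Lambda$ for some standard chart. Then the generic amplifications of this chart are active, and can be cut down to active standard charts.
\end{lemma}
\begin{proof}
Represent $P(\pi(f))$ by a series of the largest possible order $n\geq1$. Its initial term $w$ is not in $D\otimes J$. By Theorem \ref{thm:null}(3), $w(A_0)\neq0$ for generic $A_0$, so $w(A_0)$ is invertible in $D'_K$.

The determinant of $w$ is a homogeneous function of positive degree on $V_m$, invariant under conjugation. Since it is nonzero at $A_0$, Euler's identity shows that its differential is nonzero on $T$. By Proposition \ref{prop:amplify}(2), the determinant of $P(\pi'(f))$ is not constant modulo $\fm'^2$. If the amplification were not active, then $\pi'(f)$ would be conjugate to a constant modulo $\fm'^2$, a contradiction. When cutting down, let $\cL$ contain the span of a nonzero entry of the new map $L$.
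\end{proof}

Assume from now on that active standard charts exist, and let $\mu$ be \emph{the least of their multiplicities}. Lemma \ref{lem:active} applies to each of them. Cutting down does not change the multiplicity.

\begin{lemma}\label{lem:scalar}
Consider an active chart of multiplicity $\mu$ that is either standard or a generic amplification of a standard chart. Then $L_\lambda=\ell_\lambda1$ for nonzero linear forms $\ell_\lambda$.
\end{lemma}
\begin{proof}
Suppose that some $L_\lambda$ is not scalar. We can cut down so that it stays nonscalar, so we may assume that the chart is standard. Choose $\xi\in E$ with $L_\lambda(\xi)$ nonscalar. This matrix has two distinct nonzero eigenvalues. So $L_\lambda(\xi\otimes c)$ has more than $m$ distinct eigenvalues for a generic diagonal $m\times m$ matrix $c$.

Since $\xi\otimes c\in V_m$, the same is true of $L_\lambda(A_0)$ for generic $A_0$, and then of $\lambda+f_\lambda(\ep A)$. This matrix has size $\mu m$, and it shares no eigenvalue with the matrices coming from other roots of $P$. Hence a generic amplification has multiplicity less than $\mu$. By Lemma \ref{lem:active} this contradicts the choice of $\mu$.
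\end{proof}

In this situation, put $\lambda$ and $\lambda'$ in the same \emph{class} if $\ell_\lambda$ and $\ell_{\lambda'}$ are proportional. Now $L$ takes values in the field $K[f_0]$, so the Galois group permutes the $\ell_\lambda$ as it permutes the roots. Therefore all classes have the same size.

Let us describe a generic amplification of an active standard chart of multiplicity $\mu$. Put $\oO=\oK[[\ep]]$, and let
\[
R=\oO\oplus(\oO\otimes T^*)
\]
be the quotient of $\oO\ser{T^*}$ by the terms of degree at least two. We write $du$ for the linear part of $u$. The substitution $t\mapsto\ep(A+Y)$ defines a homomorphism $\oL\to M_m(R)$.

Each $\ell_\lambda(A_0)$ has $m$ distinct eigenvalues, because this holds at some diagonal point of $V_m$. Let $Q_{\lambda\alpha}$, $1\leq\alpha\leq m$, be its spectral idempotents, numbered in the same way for all $\lambda$ in one class. By Lemma \ref{lem:blocks}, the matrix $\ep^{-1}f_\lambda(\ep(A+Y))$ is conjugate to a direct sum of blocks $M_{\lambda\alpha}\in M_\mu(R)$, with
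\begin{equation}\label{eq:cluster}
M_{\lambda\alpha}\equiv\tr\big(Q_{\lambda\alpha}\,\ell_\lambda(A_0+Y)\big)\,1\mod\ep .
\end{equation}
The constant terms of the matrices $\lambda+\ep M_{\lambda\alpha}$ are diagonalizable and have disjoint spectra. So the amplification has multiplicity at most $\mu$, and hence exactly $\mu$. Thus these constant terms are scalar. By Lemma \ref{lem:scalar}, \emph{every $M_{\lambda\alpha}$ is scalar}, and the linear forms of the amplification are the $\ep\,dM_{\lambda\alpha}$.

\begin{definition}
An active standard chart of multiplicity $\mu$ is \emph{prepared} if restriction to the free plane is injective on $\operatorname{span}\{\ell_\lambda,\ell_{\lambda'}\}$ for all $\lambda,\lambda'$.
\end{definition}

By Proposition \ref{prop:cut}, the amplification just described can be cut down to a prepared chart with the same classes. In particular, prepared charts exist. \emph{We fix a prepared chart whose classes have the least possible size.}

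\begin{lemma}\label{lem:proportional}
In a generic amplification of this chart, for every class $\cC$ and every $\alpha$, the forms $dM_{\lambda\alpha}$ with $\lambda\in\cC$ are proportional.
\end{lemma}
\begin{proof}
By (\ref{eq:cluster}), the restriction of $dM_{\lambda\alpha}$ to $Z\otimes M_m$ is congruent modulo $\ep$ to $\ell_\lambda|_Z\otimes\tr(Q_{\lambda\alpha}\,\cdot\,)$. Since the chart is prepared, these tensors are nonzero, and two of them are proportional only if they have the same class and the same $\alpha$. So each class of the amplification is contained in a set $\cC\times\{\alpha\}$. By minimality it is the whole set.
\end{proof}

\subsection{The eigenvalues to all orders}

\begin{theorem}\label{thm:normal}
Let $\cC$ be a class of the fixed chart. There are $g\in\fm\oL$ and series $\psi_\lambda\in\zeta\oK[[\zeta]]$ with $\psi_\lambda'(0)\neq0$, such that $f_\lambda$ is conjugate to $\psi_\lambda(g)1$ for all $\lambda\in\cC$. The linear part of $g$ is proportional to the $\ell_\lambda$ with $\lambda\in\cC$, and is nonzero.
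\end{theorem}
\begin{proof}
We work over $\oK$. The forms of $\cC$ are nonzero on $Z$. So, after replacing $z_1$ and $z_2$ by other linear coordinates, we may assume that $\ell_\lambda=c_\lambda z_1$ for $\lambda\in\cC$. This changes neither the $\omega_p$ nor $Z$. Put $H_\lambda=c_\lambda^{-1}f_\lambda$. Suppose that for some $j\geq2$ we have, after conjugation,
\begin{equation}\label{eq:induction}
H_\lambda\equiv\phi_\lambda(g)1+W_\lambda\mod\fm^{j+1}\qquad(\lambda\in\cC),
\end{equation}
where $g\equiv z_1\bmod\fm^2$, $\phi_\lambda\equiv\zeta\bmod\zeta^2$, and $W_\lambda\in M_\mu(F_j)$. This is true for $j=2$. We shall remove $W=\bigoplus_\lambda W_\lambda$.

Take a generic amplification with $m\geq2j+5$. Choose a basis of $R^m$ in which $g(\ep(A+Y))=\ep\diag(\gamma_1,\ldots,\gamma_m)$, with $\gamma_\alpha\in R$. Lemma \ref{lem:blocks}, applied with $\fa=\ep^{j-1}R$, gives
\begin{equation}\label{eq:block}
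c_\lambda^{-1}M_{\lambda\alpha}\equiv\ep^{-1}\phi_\lambda(\ep\gamma_\alpha)1+\ep^{j-1}W_\lambda(A+Y)_{\alpha\alpha}\mod\ep^j .
\end{equation}
Here the subscript means that the $(\alpha,\alpha)$ entry is taken in each of the $\mu^2$ matrices of size $m$. Modulo $\ep$, it is taken in an eigenbasis of $z_1(A_0+Y)$, so it is unchanged when the tuple is conjugated.

Let $\eta_1\in Z\otimes M_m$ be the tangent vector that adds the identity matrix to $z_1$. Let $\eta_2\in T\otimes\oK$ be congruent, modulo the directions of conjugation, to the tangent vector that fixes $z_1$ and scales all the other coordinates. Then $d\gamma_\alpha(\eta_1)\equiv1$ and $d\gamma_\alpha(\eta_2)\equiv0$ modulo $\ep$. Fix $\alpha$, and add to $\eta_2$ an element of $\ep\oO\eta_1$ so that $d\gamma_\alpha(\eta_2)=0$.

Let $\theta$ be the operator that multiplies a word by the number of its letters other than $z_1$. Differentiating (\ref{eq:block}), we get
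\[
\frac{dM_{\lambda\alpha}(\eta_2)}{dM_{\lambda\alpha}(\eta_1)}\,1\equiv\ep^{j-1}(\theta W_\lambda)(A_0)_{\alpha\alpha}\mod\ep^j .
\]
By Lemma \ref{lem:proportional}, the left hand side does not depend on $\lambda\in\cC$. So if $\chi$ is a linear functional on $\bigoplus_\lambda M_\mu(\oK)$ with $\chi(1)=0$, then all diagonal entries of $\chi(\theta W)(A_0)$ vanish. Hence $\tr(z_1^{j+1}\chi(\theta W))$ vanishes at generic $A_0$, and so on all of $V_m$. By Theorem \ref{thm:null}(2), $\chi(\theta W)\in J+[z_1,F]$.

The space $J+[z_1,F]$ is invariant under the diagonalizable operator $\theta$, and the kernel of $\theta$ in $F_j$ is spanned by $z_1^j$. Therefore, modulo matrices over $J$,
\[
W_\lambda\equiv w1+C_\lambda z_1^j+[z_1,U_\lambda],
\]
with $w\in F_j$ independent of $\lambda$, $C_\lambda\in M_\mu(\oK)$ and $U_\lambda\in M_\mu(F_{j-1})$. By (\ref{eq:block}), $W_\lambda(A_0)_{\alpha\alpha}$ is scalar for every $\alpha$. The commutator contributes nothing to it, so $C_\lambda$ is scalar.

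Elements of $J\cap F_j$ lie in $\fm^{j+1}$. Replace $g$ by $g+w$ and $\phi_\lambda$ by $\phi_\lambda+C_\lambda\zeta^j$, and replace $H_\lambda$ by $(1+U_\lambda)H_\lambda(1+U_\lambda)^{-1}$. This gives (\ref{eq:induction}) for $j+1$. The corrections converge, and we put $\psi_\lambda=c_\lambda\phi_\lambda$.
\end{proof}

\section{Making one element algebraic}\label{sec:freeze}

We keep the chart fixed in Section \ref{sec:normal}. Let $n$ be the number of its classes, and let $g_1,\ldots,g_n\in\oL$ be the elements given by Theorem \ref{thm:normal}. Their linear parts $\ell_1,\ldots,\ell_n$ are nonzero and pairwise nonproportional on $Z$. The first two subsections are over $\oK$.

\subsection{Dependences among eigenvalues come from trace identities}

Let $\cP=(\zeta\oK[[\zeta]])^n$. For $h\in\cP$ put $h(g)=\sum_ih_i(g_i)$, and define the space of \emph{trace identities}
\[
\cH=\{h\in\cP:\ h(g)\in[\oL,\oL]\}.
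\]

\begin{lemma}\label{lem:identities}
The dimension $d$ of $\cH$ is finite, and nonzero elements of $\cH$ have order less than $n$. There are $e_0\geq n$ and finite sets $\cG_e\subseteq F_e$, $e\geq1$, such that
\begin{enumerate}
\item $\cG_e$ is linearly independent modulo $J+[F,F]$;
\item each $w\in\cG_e$ is congruent to some $h(g)$ modulo $\fm^{e+1}+[\oL,\oL]$;
\item $\cG_e=\{\ell_1^e,\ldots,\ell_n^e\}$ for $e>e_0$;
\item $\sum_{e\leq m}|\cG_e|=nm-d$ for $m\geq e_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\cH_e$ and $I_e$ be the kernel and the image of the map
\[
\cP/\zeta^e\cP\longrightarrow\oL/(\fm^{e+1}+[\oL,\oL]),\qquad h\mapsto h(g).
\]
Its domain has dimension $ne$. The largest commutative quotient of $\oL$ is a power series ring, because the relations are sums of commutators. For $e\geq n$ the commutative polynomials $\ell_1^e,\ldots,\ell_n^e$ are linearly independent. So the truncation $\cH_e\to\cH_{e-1}$ is injective for $e\geq n$, and therefore bijective for all $e$ greater than some $e_0\geq n$. Since $\cH=\varprojlim\cH_e$, the first assertions follow, and $\dim I_e=ne-d$ for $e\geq e_0$.

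Let $\cG_e\subseteq F_e$ represent a basis of the kernel of the surjection $I_e\to I_{e-1}$. For $e>e_0$ this kernel has dimension $n$ and contains the independent classes of the $\ell_i^e$. All four properties follow.
\end{proof}

\begin{lemma}\label{lem:independent}
For large $m$, the functions $\tr w$ with $w\in\bigcup_{e\leq m}\cG_e$ are algebraically independent on $V_m$. Hence their differentials are linearly independent on $T$ for generic $A_0$.
\end{lemma}
\begin{proof}
The second assertion follows from the first, since the characteristic is zero and traces are invariant under conjugation. For the first, we find an affine subspace of $V_m$ on which the Jacobian has full rank at some point.

Index rows and columns by $\mb{Z}/m$. For $1\leq e\leq m$, call $\xi\otimes\mun_{\alpha+e-1,\alpha}$ a \emph{direction of type $e$}. Let $w$ be homogeneous of degree between $1$ and $m$. At a point $\sum_\beta\xi_\beta\otimes\mun_{\beta,\beta+1}$, the derivative of $\tr w$ in this direction is zero unless $\deg w=e$, and then it equals
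\[
w^\circ(\xi_\alpha,\ldots,\xi_{\alpha+e-2},\xi).
\]
So the Jacobian at such a point splits into one block for each $e$.

For each $e\leq e_0$, Theorem \ref{thm:null}(1) provides $|\cG_e|$ cycles of length $e$ on which the values of the $w^\circ$, $w\in\cG_e$, form a nonsingular matrix. Assign disjoint intervals $\{\alpha,\ldots,\alpha+e-1\}$ to all these cycles. Let $\xi_\alpha,\ldots,\xi_{\alpha+e-2}$ be the first $e-1$ vectors of the cycle, and use its last vector for a direction of type $e$ at $\alpha$. Set the other $\xi_\beta$ equal to zero. The resulting point lies in $V_m$. It stays there when we add any combination of the chosen directions and any element of $Z\otimes M_m$. This is our affine subspace.

Consider its points $\sum_\beta(\xi_\beta+\eta_\beta)\otimes\mun_{\beta,\beta+1}$ with $\eta_\beta\in Z$. It suffices to show that each block separately has full rank for some $(\eta_\beta)$. For $e\leq e_0$, take $\eta_\beta=0$.

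Let $e_0<e\leq m$. Choose $\eta,\eta'\in Z$ and rescale the $\ell_i$ so that $\ell_i(\eta)=1$ and the numbers $c_i=\ell_i(\eta')$ are distinct. We use the directions $\eta\otimes\mun_{\alpha+e-1,\alpha}$. By passing to the terms of highest degree in $(\eta_\beta)$, we see that it is enough to make the $n\times m$ matrix
\[
\Big(\prod_{\beta=\alpha}^{\alpha+e-2}\ell_i(\eta_\beta)\Big)_{i,\alpha}
\]
have rank $n$. Set $\eta_\beta=\eta$, with the following exceptions.

If $e-1\leq m-n$, put $\eta_1=\cdots=\eta_{n-1}=\eta'$. Since $e-1\geq n$, the columns $\alpha=1,\ldots,n$ form the Vandermonde matrix $(c_i^{\,n-\alpha})$.

Otherwise each product omits between $1$ and $n-1$ consecutive indices. Assume that $m\geq n^2$, and put $\eta_{jn}=\eta'+b_j\eta$ for $1\leq j\leq n$, with the $b_j$ distinct and all $c_i+b_j$ nonzero. For each $j$, some product omits $jn$ and no other exceptional index. After scaling the rows, these columns form the Cauchy matrix $(1/(c_i+b_j))$, which is nonsingular.
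\end{proof}

\subsection{The new quadratic relations have large rank}

Suppose that each $\ell_i(A_0)$ has distinct eigenvalues $\gamma^0_{i\alpha}$, with spectral idempotents $Q_{i\alpha}$. For a tuple $q=(q_1,\ldots,q_n)$ of polynomials of degree less than $n$, define a bilinear form on $Z\otimes M_m$ by
\[
\Omega_q(\eta,\eta')=\sum_i\sum_{\alpha\neq\beta}\frac{q_i(\gamma^0_{i\alpha})}{\gamma^0_{i\alpha}-\gamma^0_{i\beta}}\,\tr\big(Q_{i\alpha}\ell_i(\eta)Q_{i\beta}\ell_i(\eta')\big).
\]

\begin{lemma}\label{lem:rank}
For $m>n$ and generic $A_0$, every $\Omega_q$ with $q\neq0$ has rank at least $(m-n)^2$.
\end{lemma}
\begin{proof}
The form depends regularly on $A_0$, and $q$ may be taken in a projective space. So the condition is open, and it suffices to verify it at one point of $V_m$. Take $\sum_\alpha\xi_\alpha\otimes\mun_{\alpha\alpha}$, with generic $\xi_\alpha\in Z$. Choose $\eta\in Z$ with all $\ell_i(\eta)\neq0$. On $\eta\otimes M_m$, the form pairs $\eta\otimes\mun_{\alpha\beta}$ only with $\eta\otimes\mun_{\beta\alpha}$, and for $\alpha\neq\beta$ the value is
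\begin{equation}\label{eq:value}
\sum_i\ell_i(\eta)^2\,\frac{q_i(\ell_i(\xi_\alpha))}{\ell_i(\xi_\alpha-\xi_\beta)} .
\end{equation}
For at least $m-n$ values of $\alpha$, the numerators are not all zero. The functions $1/\ell_i$ are linearly independent on $Z$. So, by genericity, the matrix $(1/\ell_i(\xi_\alpha-\xi_\beta))_{i,\beta}$ is nonsingular for any $n$ values of $\beta\neq\alpha$. Thus, for each such $\alpha$, (\ref{eq:value}) is nonzero for at least $m-n$ values of $\beta$.
\end{proof}

\subsection{The inductive step}

\begin{theorem}\label{thm:step}
Let $\cR\subseteq k\langle x\rangle$ be a finite set that has a standard chart over $k$, and let $f\in k\langle x\rangle$. There is an irreducible polynomial $P$ over $k$ such that $\cR\cup\{P(f)\}$ has a standard chart over $k$.
\end{theorem}
\begin{proof}
Let $P$ be the minimal polynomial of $f_0$ in the given chart. If $P(\pi(f))=0$ in $D\otimes\Lambda$, we add the coefficients of $P(\pi(f))$ to the relations of $B$. This does not change $\Lambda$, and we are done.

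Otherwise, active standard charts exist by Lemma \ref{lem:active}. Take the chart fixed in Section \ref{sec:normal}, and a generic amplification $(D',B',\pi')$ of it, so that Lemmas \ref{lem:independent} and \ref{lem:rank} apply. Let $P_1$ be the minimal polynomial over $K'$ of the constant term of $\pi'(f)$. Let $B''$ be the quotient of $B'$ by the coefficients of $P_1(\pi'(f))$. This gives a chart for $\cR\cup\{P_1(f)\}$ over $K'$. We claim that
\begin{equation}\label{eq:claim}
\widehat{B''}\text{ is $(s+d)$-traceless, of rank at least }(m-n)^2-4nm .
\end{equation}
By Lemma \ref{lem:descent}, we may prove this over $\oK((\ep))$.

\smallskip
\emph{The new relations.} Lift the $g_i$ to $\hF$. By Lemma \ref{lem:blocks}, the matrix $\ep^{-1}g_i(\ep(A+Y))$ is conjugate over $\oO\ser{T^*}$ to
\[
\diag(\gamma_{i1}+u_{i1},\ldots,\gamma_{im}+u_{im}),
\]
where $\gamma_{i\alpha}\in\oO$ lifts $\gamma^0_{i\alpha}$, and $u_{i\alpha}$ has no constant term. By Theorem \ref{thm:normal}, $\pi'(f)$ is conjugate to the diagonal matrix with entries $\lambda+\psi_\lambda(\ep\gamma_{i\alpha}+\ep u_{i\alpha})$, where $i$ is the class of $\lambda$. The roots of $P_1$ are simple and $\psi'_\lambda(\ep\gamma_{i\alpha})\neq0$. So the value of $P_1$ at such an entry is $u_{i\alpha}$ times a unit. Hence $\widehat{B''}$ is defined by the $\tau_p$ and the $u_{i\alpha}$.

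\smallskip
\emph{Their linear parts.} For $h\in\cP$ put
\[
\sigma_h=\sum_{i,\alpha}\big(h_i(\ep\gamma_{i\alpha}+\ep u_{i\alpha})-h_i(\ep\gamma_{i\alpha})\big).
\]
Modulo constants and commutators, $\sigma_h$ is the trace of the value of $h(g)$ at $\ep(A+Y)$. Neither commutators nor elements of the ideal $(\tau_1,\ldots,\tau_s)$ have linear terms. So if $w\in\cG_e$ and $h$ are related as in Lemma \ref{lem:identities}(2), then $\ep^{-e}d\sigma_h$ is congruent modulo $\ep$ to the differential of $\tr w$ on $T$. Each $d\sigma_h$ lies in the span of the $du_{i\alpha}$. By Lemmas \ref{lem:identities}(4) and \ref{lem:independent}, this span has dimension at least $nm-d$.

Choose a basis $h^1,\ldots,h^d$ of $\cH$ with linearly independent initial terms. Let $e_c<n$ be the order of $h^c$, and let $q^c$ be the derivative of its initial term. Put $\rho_c=\ep^{-e_c}\sigma_{h^c}$. Then
\begin{equation}\label{eq:rho}
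\rho_c\in\sum_{i,\alpha}\big(\kappa^c_{i\alpha}u_{i\alpha}+u_{i\alpha}^2\oO[[u_{i\alpha}]]\big),
\qquad\kappa^c_{i\alpha}\equiv q^c_i(\gamma^0_{i\alpha})\mod\ep .
\end{equation}
Since $m>n$, the vectors $\kappa^1,\ldots,\kappa^d$ are linearly independent. Since $h^c$ is a trace identity, $\rho_c$ is congruent modulo $(\tau_1,\ldots,\tau_s)$ to an element $\rho_c'$ of the commutator space. In particular $d\rho_c=0$. Thus the $\kappa^c$ are linear relations among the $du_{i\alpha}$, and by the preceding paragraph they form a basis of all such relations.

Choose $nm-d$ of the $u_{i\alpha}$ with independent linear parts. By (\ref{eq:rho}), these elements and the $\rho_c$ generate the ideal $(u_{i\alpha})$ modulo its square, and so they generate it. Take the chosen $u_{i\alpha}$ as coordinates and eliminate them. We obtain a presentation of $\widehat{B''}$ on the space $T''=\bigcap\ker du_{i\alpha}$, with $s+d$ relations, namely the images of the $\tau_p$ and the $\rho'_c$. They all lie in the commutator space. Their quadratic parts are obtained, by an invertible linear change, from the restrictions to $T''$ of the quadratic parts of the $\tau_p$ and the $\rho_c$.

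\smallskip
\emph{Their quadratic parts.} Consider a nontrivial combination of the quadratic parts of the $\tau_p$ and the $\rho_c$. As in Proposition \ref{prop:amplify}, its rank is at least that of a nontrivial $\oK$-linear combination of their reductions modulo $\ep$. If this combination involves no $\rho_c$, the rank is at least $2m^2$.

If it does, restrict it to the subspace $N\subseteq Z\otimes M_m(\oK)$ on which the reductions of all the $du_{i\alpha}$ vanish. The codimension of $N$ in $Z\otimes M_m(\oK)$ is at most $nm$. The $\tau_p$ contribute nothing on $N$. By Proposition \ref{prop:amplify}(2), modulo $\ep$ and on $N$, the matrix that we diagonalized is $\ell_i(A_0)$ plus a linear term with zero diagonal. So (\ref{eq:second}) and (\ref{eq:rho}) show that our form agrees on $N$ with $\Omega_q$, where $q$ is a nontrivial combination of the $q^c$. By Lemma \ref{lem:rank}, its rank is at least $(m-n)^2-2nm$.

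Restriction to $T''$ lowers ranks by at most $2nm$. Since also $\dim T''\geq2m^2-nm$, we have proved (\ref{eq:claim}).

\smallskip
\emph{Return to $k$.} The numbers $s$, $d$ and $n$ do not depend on $m$. So for large $m$, Proposition \ref{prop:cut} cuts our chart down to a standard chart for $\cR\cup\{P_1(f)\}$ over $K'$. Let $C\subseteq K'$ be a finitely generated $k$-subalgebra that contains
\begin{itemize}
\item the set $\Sigma$ of Corollary \ref{cor:special} for this chart;
\item the coefficients of $P_1$ and of the images of $x_1$ and $x_2$;
\item the coefficients of finitely many identities which express that $\cR$ and $P_1(f)$ are killed, and that the map is surjective modulo $\fb^2$;
\item the inverse of a minor which shows that the powers $f_0^i$, $0\leq i<\deg P_1$, of the constant term of the image of $f$ are linearly independent.
\end{itemize}
By Theorem \ref{thm:Pop} there is a $k$-homomorphism $C\to k$. Let $P$ be the image of $P_1$. The algebra $D'$ is defined over $k$, so the specialized data form a chart for $\cR\cup\{P(f)\}$ over $k$. It is standard by Corollary \ref{cor:special}. Finally, $P$ is the minimal polynomial of an element of the division algebra $D'$, and so it is irreducible.
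\end{proof}

\section{Solution of the Kurosh problem over $\mb{Q}$}\label{sec:proof}

\begin{theorem}\label{thm:henselian}
There is an infinite dimensional algebraic division algebra $\cD$ with center $k$ that is generated by two elements as a $k$-algebra. The degree over $k$ of each of its elements is a product of distinct primes from $\Pi$.
\end{theorem}
\begin{proof}
Let $f_1,f_2,\ldots$ be all the elements of $k\langle x\rangle$. By Example \ref{ex:start} and Theorem \ref{thm:step}, there are irreducible polynomials $P_j$ such that each set
\[
\cR_j=\{P_1(f_1),\ldots,P_j(f_j)\}
\]
has a standard chart $(D_j,B_j,\pi_j)$ over $k$. Let $I$ be the ideal generated by all the $\cR_j$, and put $\cD=k\langle x\rangle/I$.

An ideal of finite codimension in a finitely generated algebra is finitely generated. So if $\cD$ were finite dimensional, then $I=(\cR_j)$ for some $j$, against Corollary \ref{cor:infinite}. In particular $\cD\neq0$. Every element of $\cD$ is a root of an irreducible polynomial, and therefore generates a field over $k$. Thus $\cD$ is an algebraic division algebra. Since $P_j$ has a root in $D_j$, its degree divides $\deg D_j$.

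Suppose that the image of $f_j$ is central. Then $[f_j,x_1]$ and $[f_j,x_2]$ lie in $(\cR_l)$ for some $l\geq j$. The surjection $k\langle x\rangle/(\cR_l)\to D_l$ sends $f_j$ to a root of $P_j$ in $k$. So $P_j$ is linear, and the image of $f_j$ in $\cD$ lies in $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $k$ be the Henselization of $k_0$. It is countable and algebraic over $k_0$, and it has the same residue field and value group. Let $\Pi$ be an infinite set of prime degrees of cyclic extensions of the residue field. For $m\in\Pi$, such an extension lifts to an unramified cyclic extension of $k$ of degree $m$. A uniformizer is not a norm from it, so the associated cyclic algebra $\Delta_m$ is a division algebra.

Let $\cD$ be given by Theorem \ref{thm:henselian}, and let $\cD_0$ be the $k_0$-subalgebra generated by $x_1$ and $x_2$. It is a domain and is algebraic over $k_0$, so it is a division algebra. It spans $\cD$ over $k$. Hence its center is contained in $k$, and $\cD_0$ is infinite dimensional over that center.
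\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
A number field has a discrete valuation with a finite residue field. A finitely generated field of positive transcendence degree over $\mb{Q}$ has a discrete valuation whose residue field $\kappa$ is finitely generated over $\mb{Q}$. The algebraic numbers in $\kappa$ form a number field. So a cyclic extension of $\mb{Q}$ of sufficiently large prime degree gives a cyclic extension of $\kappa$ of the same degree. In both cases Theorem \ref{thm:main} applies.
\end{proof}

\begin{corollary}
For every field $k_0$ as in Theorem \ref{thm:main}, there are $2^{\aleph_0}$ pairwise nonisomorphic division algebras with the properties stated there.
\end{corollary}
\begin{proof}
Let $k_1\subseteq k$ be the center of $\cD_0$. The simple algebra $\cD_0\otimes_{k_1}k$ maps onto $\cD$, so it is isomorphic to $\cD$. Hence the degree over $k_1$ of each element of $\cD_0$ is a product of distinct primes from $\Pi$.

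Let $\Pi$ run through $2^{\aleph_0}$ admissible sets with pairwise finite intersections. If two of the resulting algebras were isomorphic, their elements would have bounded degree over the center. By \cite{Jacobson} they would then be finite dimensional over it.
\end{proof}

\begin{remark}
The center of $\cD_0$ is algebraic over $k_0$, but we do not claim that it equals $k_0$. Characteristic zero is used in Theorems \ref{thm:null} and \ref{thm:normal} and in Lemmas \ref{lem:active} and \ref{lem:independent}, and countability is used to list the $f_j$. The argument does not settle the problem in positive characteristic or over uncountable fields.
\end{remark}

\end{document}
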